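\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[Solitary waves of equal speed and spatial chaos]{Infinitely many solitary water waves of one speed, and spatial chaos, via index changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

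\begin{abstract}
We prove that there is a Froude number at which the irrotational gravity water wave problem has infinitely many solitary waves. As the wave of extreme form is approached, the speed oscillates about its limit with the ratio predicted by Longuet-Higgins and Fox. As an application, we show that steady gravity waves on water of finite depth are spatially chaotic: any finite number of these solitary waves can be chained in any order, with fixed mass flux, Bernoulli constant and flow force.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Steady water waves can be regarded as the orbits of a reversible Hamiltonian system whose time is the horizontal coordinate. A solitary wave is then a symmetric homoclinic orbit. Solitary waves come in a family that starts at the flat surface and ends at a wave of extreme form, which has a corner of $120^\circ$ at its crest \cite{AT,AFT}. We are interested in how many of them travel with the same speed.

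In 1974, Longuet-Higgins and Fenton \cite{LF} found numerically that the fastest solitary wave is not the highest one. Longuet-Higgins and Fox \cite{LHF1,LHF2,LHF3} explained this by a formal matched expansion at the crest. If $\eps$ is the cube of the fluid speed at the crest, suitably normalized, their formula for the Froude number is
\begin{equation}\label{eq:LHF}
\mathrm{Fr}\approx \mathrm{Fr}_\infty+C\eps\cos(\mu\log\eps+c),
\end{equation}
where $\mu=0.714\ldots$ is the positive root of
\begin{equation}\label{eq:mu}
\mu\tanh\frac{\pi\mu}{2}=\frac1{\sqrt3}.
\end{equation}
In particular, infinitely many solitary waves should have the Froude number $\mathrm{Fr}_\infty$.

The closest rigorous result is due to Plotnikov \cite{Plot}. He showed that the Morse index is unbounded near the extreme wave, and deduced that infinitely many Froude numbers carry at least \emph{two} solitary waves. Buffoni, Dancer and Toland \cite{BDT} used the same phenomenon to find subharmonic bifurcations of periodic waves, and McLeod \cite{McL} proved that the slope near an almost extreme crest exceeds $30^\circ$. See \cite{survey} for a survey. An unbounded index does not by itself give many waves of one speed, since a function can have infinitely many turning points and take each value at most three times. To our knowledge the oscillation in \eqref{eq:LHF} has remained a formal prediction.

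A second question concerns the dynamics of the Hamiltonian system. Zufiria \cite{Zuf1,Zuf2} computed bifurcation trees of periodic waves that resemble those of area-preserving maps, and Baesens and MacKay \cite{BM}, working on deep water, predicted spatially chaotic waves. Complicated steady waves have been constructed with surface tension \cite{BGT} and with vorticity \cite{KL}, and asymmetric periodic waves are studied in \cite{Seth,WYZ}. We know of no proof of spatial chaos for irrotational pure gravity waves.

The purpose of this paper is to settle the first question and, in finite depth, the second. One step parallels the principle of Kim, Kim and Kwon \cite{KKK}: if the index changes along a family of symmetric orbits of a reversible system, then the family degenerates, and the invariance of local homology forces further symmetric orbits at nearby parameters. Here the index is a finite Morse index, so no Floer theory is needed, and the new orbits are the pairs of waves near a turning point of the speed. We then blow up the crest at these degenerate waves and show that consecutive turning points are \emph{nested}.

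Several tools are borrowed. The operator that defines the index, and the fact that the index is unbounded, are Plotnikov's \cite{Plot}. The monotone quantities of Section \ref{sec:jacobi} are modelled on the Hamiltonian identity of Cabr\'e and Sol\`a-Morales \cite{CSM}, as used by Frank, Lenzmann and Silvestre \cite{FLS} to prove simplicity of eigenvalues. That several homoclinic loops of a saddle generate symbolic dynamics on nearby energy levels is an idea of Turaev and Shilnikov \cite{TS}.

\section{Statement of the results}

\subsection{Setup}
A \emph{steady wave} with gravitational constant $\lambda>0$ and mass flux $m>0$ is a pair $(\eta,\psi)$ of smooth functions with bounded derivatives such that $\inf\psi_Y>0$ and
\[
\begin{aligned}
&\Delta\psi=0&&\text{for }-1<Y<\eta(X),\\
&\psi=0&&\text{on }Y=-1,\\
&\psi=m,\quad |\nabla\psi|^2+2\lambda Y=1&&\text{on }Y=\eta(X).
\end{aligned}
\]
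Thus the Bernoulli constant is normalized. The pressure is $p=\frac12(1-|\nabla\psi|^2)-\lambda Y$, and the \emph{flow force} $\int_{-1}^{\eta}(p+\psi_Y^2)\,dY$ is independent of $X$.

A steady wave is \emph{solitary} if $m=1$, $\eta\not\equiv0$, and $\eta\to0$, $\nabla\psi\to(0,1)$ as $|X|\to\infty$. Its Froude number is $\mathrm{Fr}=\lambda^{-1/2}$. We use two known facts.
\begin{itemize}
\item Every solitary wave has $\lambda<1$. After a translation, $\eta$ is even and positive, and $\eta'<0$ on $(0,\infty)$. See \cite{CS} and \cite[Corollary 1.2]{KLW}.
\item There are exponentially decaying solitary waves with arbitrarily small fluid speed at the crest \cite{AT}.
\end{itemize}
The \emph{crest parameter} of a solitary wave is
\[
\eps=\lambda^{-1}\big(1-2\lambda\eta(0)\big)^{3/2}.
\]

\subsection{Waves of equal speed, and chaos}
Let $\mu$ be given by \eqref{eq:mu}.

\begin{theorem}\label{thm:A}
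There is a real-analytic curve $(\lambda(t),\eta_t)$, $t\ge t_0$, of solitary waves with crest parameter $e^{-t}$ for which the following assertions hold.
\begin{enumerate}
\item As $t\to\infty$, $\lambda(t)$ converges to a limit $\lambda_\infty\in(0,1)$.
\item There are $t_k\to\infty$ with $\lambda'(t_k)=0$ such that
\[
t_{k+1}-t_k\to\frac\pi\mu,\qquad \frac{\lambda(t_{k+1})-\lambda_\infty}{\lambda(t_k)-\lambda_\infty}\to-e^{-\pi/\mu}.
\]
\item For every large $k$ there is $t_k^*\in(t_k,t_{k+1})$ with $\lambda(t_k^*)=\lambda_\infty$ and $\lambda'(t_k^*)\neq0$.
\end{enumerate}
In particular, infinitely many solitary waves, of pairwise different heights, have the Froude number $\lambda_\infty^{-1/2}$.
\end{theorem}

Let $\kappa\in(0,\pi/2)$ be the root of $\kappa\cot\kappa=\lambda_\infty$.

\begin{theorem}\label{thm:B}
Let $\eta_1,\dots,\eta_M$ be any $M\ge2$ of the waves $\eta_{t_k^*}$. There are $\delta_0,C>0$ with the following property. For every $\delta\in(0,\delta_0)$ and every sequence $(i_j)\in\{1,\dots,M\}^\Z$ there is a steady wave with
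\[
\lambda=\lambda_\infty,\qquad m=\sqrt{1-2\delta},\qquad\text{flow force }1+\tfrac12\lambda_\infty,
\]
and there are points $X_j$ with $X_0=0$, such that
\[
\big|X_{j+1}-X_j-\kappa^{-1}\log(1/\delta)\big|\le C
\]
and
\[
\eta(X)=\eta_{i_j}(X-X_j)+o(1)\qquad\text{for }\tfrac12(X_{j-1}+X_j)\le X\le\tfrac12(X_j+X_{j+1}).
\]
Here $o(1)\to0$ as $\delta\to0$, uniformly in $X$, $j$ and the sequence. If the sequence is periodic, so is the wave. All these waves satisfy common bounds on all derivatives.
\end{theorem}

\begin{corollary}\label{cor:C}
Fix $M\geq2$ and a sufficiently small $\delta>0$. There is a translation-invariant set of steady waves, compact for locally uniform convergence, which share the mass flux, Bernoulli constant and flow force, and on which the horizontal translations have topological entropy at least
\[
\frac{\log M}{\kappa^{-1}\log(1/\delta)+C}>0.
\]
It contains uncountably many non-periodic waves, no two of which are translates of each other.
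\end{corollary}

\begin{remark}
\begin{enumerate}
\item Assertion (2) of Theorem \ref{thm:A} gives the spacing and the ratio $e^{-\pi/\mu}\approx0.012$ that follow from \eqref{eq:LHF}. We do not prove the full expansion \eqref{eq:LHF}.
\item Benjamin and Lighthill \cite{BL} proposed to label steady waves by mass flux, Bernoulli constant and flow force. By Corollary \ref{cor:C}, one label can belong to uncountably many waves.
\item The word $123$ gives periodic waves without an axis of symmetry. We claim no priority for this consequence; compare \cite{WYZ}.
\item Our arguments need finite depth. The corresponding questions on deep water are not treated here.
\end{enumerate}
\end{remark}

\subsection{The index}
In conformal variables, the second variation at a solitary wave is equivalent to $T=\cC-q$ \cite{Plot}. Here $\cC$ is the Dirichlet-to-Neumann operator of a strip and $q$ is an explicit potential, see \eqref{eq:q}. As in \cite{KKK}, the relevant index is that of half of the orbit: it is the number of negative eigenvalues of $T$ on even functions. Near an almost extreme crest, $q\approx1/(\sqrt3|x|)$. The model problem with this potential has the oscillating solutions $|x|^{\pm i\mu}$, and they are responsible for the index changes.

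\subsection{Outline of the proofs of the theorems}
A monotonicity formula shows that a solution of the linearized problem is determined by its value at the crest. This gives the curve of Theorem \ref{thm:A}, and shows that the index can change only at zeros of $\lambda'$. Since the index is unbounded, there are arbitrarily large zeros $t_n$.

At such a zero, the tangent vector $\varphi_{t_n}$ of the curve lies in the kernel of $T$. Pairing it with $\varphi_{t_n+s}$ expresses $\lambda'(t_n+s)$ by an integral which concentrates at the crest. After rescaling, both tangent vectors converge to dilates of a single function. The uniqueness statement above and a Fredholm argument show that this function has a non-zero oscillating tail. It follows that $\lambda'(t_n+s)$ is asymptotically proportional to $e^{-s}\sin\mu s$, and Theorem \ref{thm:A} follows.

For Theorem \ref{thm:B} we glue the waves by the implicit function theorem. Their mutual distances are then adjusted so that a conserved quantity has the same value in every trough.

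\section{Index theory of solitary waves}

\subsection{Babenko's equation}
We work in the strip $\R\times[-1,0]$ with coordinate $z=x+iy$, and call $y=0$ the \emph{top}, $y=-1$ the \emph{bottom} and $x=0$ the \emph{axis}. For a function $w$ on the top, let $U_w$ be its harmonic extension vanishing on the bottom, and let $\cC w=\p_yU_w|_{y=0}$. The symbol of $\cC$ is $\xi\coth\xi$. Babenko's equation \cite{Bab} is $E_\lambda(w)=0$, where
\[
E_\lambda(w)=(\cC-\lambda)w-\lambda\cN(w),\qquad \cN(w)=w\,\cC w+\tfrac12\cC(w^2).
\]
We assume that $w$ is uniformly locally in $H^2$, and call it \emph{admissible} if $\inf(1-2\lambda w)>0$ and $\inf(1+\cC w)>0$. Put $U=U_w$ and $V=U_{w^2}$. The functions
\[
W=1+U_y+iU_x,\qquad \widetilde W=1-(U-\lambda V)_y-i(U-\lambda V)_x
\]
are holomorphic and real on the bottom. On the top, $(1-2\lambda w)\overline W-\widetilde W=2E_\lambda(w)$, so that
\begin{equation}\label{eq:RH}
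2E_\lambda(w)\,W=(1-2\lambda w)|W|^2-W\widetilde W.
\end{equation}
We also define
\begin{equation}\label{eq:S}
S(x)=\frac12\int_{-1}^0\Big(U_y^2-U_x^2-\lambda(U_yV_y-U_xV_x)\Big)dy-\frac\lambda2w^2.
\end{equation}
Direct computation gives
\begin{equation}\label{eq:Sprime}
S'=w'E_\lambda(w),\qquad \int_{-1}^0\re(W\widetilde W)\,dy=1-2S.
\end{equation}

\begin{lemma}\label{lem:bab}
An admissible solution of $E_\lambda(w)=0$ is smooth. It defines a steady wave with mass flux $m=\sqrt{1-2S}$ and flow force $1+\lambda/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:RH}, the bounded holomorphic function $W\widetilde W$ is real on both boundaries. It is therefore a constant $m^2>0$, and $m^2=1-2S$ by \eqref{eq:Sprime}. Thus $(1-2\lambda w)|W|^2=m^2$ on the top. As $\re W>0$ in the strip, $\log W$ is defined, and Schauder estimates for it give smoothness.

The primitive $Z=X+iY$ of $W$ with $Y=y+U$ maps the strip conformally onto the region below a graph, and $\psi=m(y+1)$ is a steady wave. The flow force is the integral, from bottom to surface, of the closed form
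\[
(\tfrac12-\lambda Y)\,dY+\tfrac12\im\big((m/W)^2dZ\big)=(\tfrac12-\lambda Y)\,dY+\tfrac12\im(\widetilde W\,dz).
\]
Integration along $x=\text{const}$ gives $1+\lambda/2$.
\end{proof}

Conversely, for an exponentially decaying solitary wave written in conformal variables, the surface condition reads $(1-2\lambda w)\overline W=1/W$. Hence $\widetilde W=1/W$ and $E_\lambda(w)=0$.

The linearization of $E_\lambda$ at $w$ is
\begin{equation}\label{eq:L}
L_w=(1-2\lambda w)(\cC-\lambda)+B_w,\qquad B_w=-2\lambda^2w-\lambda\,\cC w-\lambda[\cC,w].
\end{equation}
The symbol of $\cC$ is Lipschitz, so $B_w$ has order zero. If $\lambda<1$ and $w\in H^k$ is admissible, $k\ge2$, then $B_w\colon H^k\to H^{k-1}$ is compact and $L_w$ is Fredholm of index zero. This holds on the line and on a circle.

\subsection{Bounds for solitary waves}
Let $\cS$ be the set of pairs $(\lambda,w)\in(0,1)\times H^2(\R)$ such that $w\ne0$ is an even admissible solution. These are solitary waves, so $w>0$, and $w'<0$ on $(0,\infty)$. Write
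\[
W=e^{-f},\qquad f=\tau-i\theta,\qquad A=e^{3\tau}/\lambda,
\]
and let $D=[0,\infty)\times[-1,0]$. In $D$ we have $-\pi/2<\theta\le0$, with $\theta=0$ on the axis and on the bottom. On the top, $e^{2\tau}=1-2\lambda w$, and hence
\begin{equation}\label{eq:top}
A'=-3\sin\theta,\qquad \theta_y=-\tau'=\frac{\sin\theta}A,\qquad A(0)=\eps.
\end{equation}
Plotnikov's potential is
\begin{equation}\label{eq:q}
q=\theta'+\frac{\cos\theta}{A}.
\end{equation}

\begin{lemma}\label{lem:tail}
For $\lambda_2<1$ there are $\beta_0,C>0$ with the following property. Let $\varphi$ be harmonic in $[x_0,\infty)\times[-1,0]$, vanish on the bottom and tend to zero at infinity. Suppose that $|\varphi_y-k\varphi|\le c\,e^{-\beta_0(x-x_0)}$ on the top, where $k(x)\le\lambda_2$. Then
\[
|\varphi|\le C\Big(c+\max_{x=x_0}|\varphi|\Big)e^{-\beta_0(x-x_0)}.
\]
\end{lemma}

\begin{proof}
Choose $a>0$ with $\lambda_2(1+a)<1$. Then $y+1+a$ is a positive strict supersolution, so the comparison principle holds. For small $\beta_0$, a multiple of $e^{-\beta_0x}\sin\beta_0(y+1+a)$ is a barrier.
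\end{proof}

Applying this to $\theta$, we see that each wave in $\cS$ decays exponentially with its derivatives. The next lemma is the classical pressure inequality, see \cite{Spi}.

\begin{lemma}\label{lem:u}
The functions $e^\tau\cos\theta$ and $A\cos\theta$ increase on $(0,\infty)$.
\end{lemma}

\begin{proof}
The pressure $p=\frac12(1-e^{2\tau})-\lambda Y$ is superharmonic. It vanishes on the top, has $p_y=-\lambda\re W<0$ on the bottom, and tends to $-\lambda y\geq 0$ at infinity. So $p>0$ inside, and Hopf's lemma gives $0>p_y=-e^{2\tau}q$ on the top. Finally, $(\log(e^\tau\cos\theta))'=q|\tan\theta|$, and $\tau$ increases.
\end{proof}

Put $\rho=\min\{\eps+|z|,1\}$. We write $a\asymp b$ if $a/b$ lies between positive constants.

\begin{proposition}\label{prop:bounds}
Let $\eps_0<1$. The following bounds hold uniformly for the waves in $\cS$ with $\eps\le\eps_0$.
\begin{enumerate}
\item $\frac14<\lambda\le\lambda_1<1$.
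\item In $D$ we have $e^{3\tau}\asymp\rho$ and $|f^{(j)}|\le C_j\rho^{-j}$ for $j\ge1$. On the top, $\cos\theta\ge c>0$.
\item For $x\ge1$ and $j\ge0$ we have $|f^{(j)}|\le C_je^{-\beta_0x}$. Moreover $q\le\lambda_2<1$ for $x\ge x_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Adding $\int E_\lambda(w)=0$ and $\int wE_\lambda(w)=0$ gives Starr's identity \cite{Starr}
\[
(1-\lambda)\int w(1+\cC w)=\frac{3\lambda}2\int w^2(1+\cC w).
\]
Since $2\lambda w<1$, it implies $\lambda>1/4$, and so $w<2$.

From $e^{3\tau}\le\eps_0+3|x|$ we get $w\ge c$ on a fixed interval around $0$. Test the equation with a cutoff $\chi=\chi_1(x/R)\ge0$. We have $\|(\cC-1)\chi\|_{L^1}=O(1/R)$ and
\[
\int\chi w\,\cC w=\iint\Big(\chi|\nabla U|^2-\frac12\chi''U^2\Big)\ge-\frac CR .
\]
Thus $C(1-\lambda)R+C/R\ge\int\chi w^2\ge c$. A fixed large $R$ gives the upper bound for $\lambda$.

(2) Clearly $\eps\le A\le\eps+3x$ on the top. For $0<r\le1$, apply Green's formula in $(0,r)\times(-r,0)$ to $|\theta|$ and $h=\sin(\pi x/r)\sinh(\pi(y+r)/r)$. It gives, on the top,
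\[
\int_0^r\frac{\sin|\theta|}{A}\,h\,dx\le\frac{\pi\coth\pi}r\int_0^r|\theta|\,h\,dx .
\]
Since $A$ increases and $\sin|\theta|\ge2|\theta|/\pi$, we obtain $A(r)\ge r/5$. Together with $\lambda A\le 1$ this shows $A\asymp\rho$ on the top.

Now $\theta$ is a bounded harmonic function with Neumann data \eqref{eq:top}. Boundary estimates in half discs of radius $\rho/4$ bound its derivatives, one order at a time. Elsewhere we use interior estimates and reflection. Integrating $\nabla\tau$ gives $e^{3\tau}\asymp\rho$ in $D$.

Let $\bar\tau(r)$ be the mean of $\tau$ over the quarter circle $|z|=r\le1$. The Cauchy--Riemann equations give $r\bar\tau'(r)=\frac2\pi|\theta(r,0)|$, while $\bar\tau=\frac13\log(\eps+r)+O(1)$. So for a fixed large $R$, every interval $[x/R,x]\subset(0,1]$ contains a point where $|\theta|\le\pi/3$. By Lemma \ref{lem:u}, $\cos\theta\ge c$ on $[0,1]$, and then on the whole top.

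(3) We first show that $w\to0$ at infinity uniformly. Otherwise $w_n(x_n)\ge c>0$ with $x_n\to\infty$. Since the $w_n$ are monotone and bounded, suitable translates converge smoothly to a constant $a\ge c$. In the limit,
\[
(1-\lambda)a=\tfrac32\lambda a^2,\qquad(1-2\lambda a)(1+a)^2=1 .
\]
These equations give $(\lambda-1)^3=0$ and $a=0$, a contradiction. So $1/A$ is bounded by a constant smaller than $1$ for large $x$. Lemma \ref{lem:tail} for $\theta$ and Schauder estimates complete the proof.
\end{proof}

\subsection{Jacobi fields and the index}\label{sec:jacobi}
Let $Q=\{x\ge0,\ y\le0\}$. We shall also consider limits of the functions $f$ and of their rescalings. By a \emph{flow} we mean a holomorphic $f=\tau-i\theta$ on a part of $Q$ which is real on the axis, and such that on the top $A'=-3\sin\theta$, $\cos\theta>0$ and $A\cos\theta$ is non-decreasing. We keep the notation $W=e^{-f}$ and \eqref{eq:q}.

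A \emph{Jacobi field} of a flow is a holomorphic function $J=\sigma-i\vartheta$ which is real on the axis, is real on the bottom if there is one, and satisfies
\begin{equation}\label{eq:jac}
(A\sigma)'=-\vartheta\cos\theta\qquad\text{on the top.}
\end{equation}
This is the linearization of $A'=-3\sin\theta$. Put $b=1/(A\cos\theta)$, so that $b'\le0$. By \eqref{eq:jac}, $\im J^2=b\,((A\sigma)^2)'$ on the top. Let $\Gamma_r$ be the quarter circle from $-ir$ to $r$, and define
\begin{align*}
\cH_1(x)&=\int_{-1}^0\re J^2\,dy-b(A\sigma)^2,\\
\cH_2(r)&=\im\int_{\Gamma_r}J^2\,dz-b(A\sigma)^2,\\
\cH_3(r)&=\im\int_{\Gamma_r}J^2\,\frac{dz}z-\frac br(A\sigma)^2,
\end{align*}
where the last terms are evaluated at the endpoint on the top. Cauchy's theorem gives
\begin{equation}\label{eq:mono}
\cH_1'=-b'(A\sigma)^2\ge0,\qquad \cH_2'\ge\sigma(0,-r)^2,\qquad \cH_3'\ge\frac b{r^2}(A\sigma)^2 .
\end{equation}

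\begin{lemma}\label{lem:uniq}
Let $f$ be a flow with $\inf\cos\theta>0$ on the top. A Jacobi field $J$ vanishes in each of the following cases.
\begin{enumerate}
\item $f$ is defined on $D$, at infinity $\theta\to0$, $A\to1/\lambda>1$ and $J$ tends to a constant, and $J(0)=0$.
\item $f$ is defined on $D\setminus\{0\}$ and $A\le3x$, the behaviour at infinity is as in $(1)$, and $J$ is bounded.
\item $f$ is defined on $Q$, $A\le1+3x$, $J=O(|z|^{-3/4})$ at infinity, and $J(0)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In cases (1) and (2) we have $\cH_1(0+)=\int\sigma(0,y)^2dy$ and $\cH_1(\infty)=(1-1/\lambda)J(\infty)^2\le0$. In case (3), $\cH_2(0)=\cH_2(\infty)=0$. By \eqref{eq:mono}, $J$ vanishes on the axis, and hence everywhere.
\end{proof}

Let $\Phi$ be holomorphic, and put
\[
\varphi=\im\Phi,\qquad v=\im(W\Phi),\qquad K=-(W\Phi)'/W=\Phi f'-\Phi'.
\]
Expanding and using $\tau'=-\sin\theta/A$, we find on the top
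\begin{equation}\label{eq:plot}
\varphi_y-q\varphi=-\re K-\lambda e^{-2\tau}v .
\end{equation}
Suppose that $\varphi_y=q\varphi$, that $\re\Phi=0$ on the axis, and that $\varphi=0$ on the bottom if there is one. Differentiating $e^{2\tau}\re K=-\lambda v$ and using $v'=-\im(WK)$ then shows that $K$ is a Jacobi field.

Now let $(\lambda,w)\in\cS$, and let $(\dot\lambda,v)\in\R\times H^2$ solve the linearized Babenko equation. By \eqref{eq:L}, $v$ is smooth. Let $\dot Z$ be holomorphic with $\im\dot Z=U_v$, and put $\Phi=\dot Z/W$. If $v$ is even, we take $\re\dot Z=0$ on the axis. The linearization of $W\widetilde W$ is holomorphic, real on both boundaries by \eqref{eq:RH}, and zero at infinity. So it vanishes, which means that
\[
e^{2\tau}\re K=-\lambda v-\dot\lambda w .
\]
With $T=\cC-q$ we conclude from \eqref{eq:plot} that
\begin{equation}\label{eq:Tphi}
T\varphi=\dot\lambda\,g,\qquad g=we^{-2\tau}=\frac{e^{-2\tau}-1}{2\lambda}.
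\end{equation}
By Lemma \ref{lem:tail}, $\varphi$ decays exponentially. If $v$ is even, differentiation shows that $J=K-\dot\lambda/(3\lambda)$ is a Jacobi field. It tends to $-\dot\lambda/(3\lambda)$ at infinity, and the variation of $\log\eps$ is $3J(0)$.

\begin{proposition}\label{prop:curve}
There is a curve $(\lambda(t),w_t)\in\cS$, $t\ge t_0>0$, with $\eps=e^{-t}$, which is analytic in every $H^k$. If $\lambda'(t)\ne0$, then $T_t$ has no even kernel and $\ker L_{w_t}=\R w_t'$.
\end{proposition}

\begin{proof}
On even functions, the derivative of $(\lambda,w)\mapsto(E_\lambda(w),\log\eps)$ is Fredholm of index zero. It is injective by Lemma \ref{lem:uniq}(1). So near each of its points $\cS$ is an analytic curve parametrized by $t=-\log\eps$. By \cite{AT} there is a point with $t=t_0>0$. By Proposition \ref{prop:bounds}, the part of $\cS$ where $t_0\le t\le t_1$ is compact for every $t_1$. So the curve extends to all $t\ge t_0$.

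Let $J_t$ be the Jacobi field of the tangent vector. Then $J_t(0)=-\frac13$ and $J_t(\infty)=-\lambda'/(3\lambda)$. Assume that $\lambda'(t)\ne0$. By Lemma \ref{lem:uniq}(1), every Jacobi field that tends to a constant is a multiple of $J_t$. Hence one that tends to zero vanishes. This shows that $L_{w_t}$ has no even kernel. If $T_t\varphi=0$ with $\varphi$ even, it shows that $K=0$. Then $W\Phi$ is a constant which is real on the bottom and imaginary on the axis, so $\varphi=0$.

On odd functions, \eqref{eq:plot} shows that $\im(1/W)=-e^\tau\sin\theta$ lies in the kernel of $T_t$. It is positive in the interior of $D$. It is therefore the ground state of the problem in $D$ with Dirichlet conditions on the axis and the bottom, and it spans the odd kernel. So an odd $v\in\ker L_{w_t}$ has $\dot Z=c_1+c_2W$ with real constants, that is, $v=c_2w_t'$.
\end{proof}

We normalize $Z_t(-i)=-i$. The tangent vector is then described by
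\[
J_t=\p_tf_t-\frac{\lambda'}{3\lambda},\qquad \Phi_t=\frac{\p_tZ_t}{W_t},\qquad\varphi_t=\im\Phi_t .
\]
We denote by $\ind(t)$ the number of negative eigenvalues of $T_t$ on even functions. It is finite, because $q$ is bounded and tends to $\lambda<1$ at infinity.

For $r>0$ put $f^r(z)=f(rz)-\frac13\log(\lambda r)$. This is a flow with $\lambda=1$. The Stokes corner flow is
\[
f^*=\tfrac13\log(\tfrac32iz),\qquad A^*=\tfrac32x,\qquad\theta^*=-\tfrac\pi6,\qquad q^*=\frac1{\sqrt3\,x},
\]
where the last three values are taken on the top. The next lemma is a form of the Stokes conjecture, proved in \cite{AFT,Plot2}. In our setting \eqref{eq:mono} gives a short proof.

\begin{lemma}\label{lem:corner}
If $r_n\to0$ and $e^{-t_n}/r_n\to0$, then $f_{t_n}^{r_n}\to f^*$ in $C^\infty_{\rm loc}(Q\setminus\{0\})$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:bounds}, a subsequence converges to a flow $f$ with $A\asymp x$, $\cos\theta\ge c$ and $|f^{(j)}|\le C_j|z|^{-j}$. Differentiating the family $f^r$ at $r=1$ gives the bounded Jacobi field $J=zf'-\frac13$. For this field $\cH_3$ is bounded and $\cH_3'\ge c\sigma^2/r$. Thus $\int\sigma^2dr/r<\infty$ on the top.

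By the derivative bounds, $\sigma$ and $r\sigma'$ tend to zero as $r\to0$ and as $r\to\infty$, and so does $\vartheta$ by \eqref{eq:jac}. Any limit of $J(r\,\cdot)$ at either end then vanishes on the top, and hence identically. So $\cH_3(0+)=\cH_3(\infty)=0$. It follows that $\sigma=0$ on the top, and $J=0$. The boundary conditions now give $f=f^*$.
\end{proof}

The next proposition parallels the principle of \cite{KKK}.

\begin{proposition}\label{prop:index}
We have $\ind(t)\to\infty$. Consequently $\lambda'$ has arbitrarily large zeros.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:corner} there is $R$ such that $xq_t(x)\ge\frac12$ for $R\eps\le x\le1/R$. Let $\varphi=\chi(\log|z|)$ be supported in this range of radii. Dirichlet's principle gives
\[
\langle T_t\varphi,\varphi\rangle\le\pi\int\chi'^2-\int\chi^2 .
\]
The right side is negative on the span of half sine waves of length $6$ with disjoint supports. So $\ind(t)\ge t/6-C$. On an interval without zeros of $\lambda'$ the operators $T_t$ are invertible on even functions, so the index is constant there.
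\end{proof}

\subsection{Local analysis at the crest}
We use polar coordinates $iz=re^{i\omega}$, so that $\omega=0$ on the axis and $\omega=\pi/2$ on the top of $Q$. Consider even harmonic functions with $\varphi_y=q^*\varphi$. The separated solutions are $r^\gamma\cos\gamma\omega$, where $\gamma^2$ is an eigenvalue of
\begin{equation}\label{eq:SL}
-h''=\gamma^2h,\qquad h'(0)=0,\qquad h'(\pi/2)=h(\pi/2)/\sqrt3 .
\end{equation}
These \emph{indicial roots} are $\gamma=\pm i\mu$ and real numbers with $|\gamma|>1$.

\begin{lemma}\label{lem:gap}
There are a constant $C$ and a $C^3$-neighborhood $\mathcal U$ of $f^*$ on $Q\cap\{\frac12\le|z|\le2\}$ with the following property. Suppose that $f^r\in\mathcal U$ for $r_1\le r\le r_2$, and let $J$ be a Jacobi field on $Q\cap\{r_1\le|z|\le r_2\}$. Then
\[
|J(z)|\le C\Big((r_1/|z|)^{3/4}\sup_{|z|\le2r_1}|J|+\sup_{|z|\ge r_2/2}|J|\Big).
\]
\end{lemma}

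\begin{proof}
Otherwise there are counterexamples $J_n$, for shrinking $\mathcal U$, such that the maximum of $|J_n|$ divided by the bracket tends to infinity. Rescale so that this maximum is attained at a point $z_n$ with $|z_n|=1$ and $|J_n(z_n)|=1$. Then $|J_n|\le|z|^{-3/4}+1$ and $2r_1\le1\le r_2/2$ for large $n$.

By \eqref{eq:jac} and Schauder estimates, a subsequence converges to a non-zero Jacobi field $J$ of $f^*$. If $r_1\not\to0$ or $r_2\not\to\infty$ along it, then $J$ vanishes on an end zone, which is impossible for a holomorphic function. So $J$ is defined on $Q\setminus\{0\}$.

For $f^*$, equation \eqref{eq:jac} says that $\varphi=\im(zJ)$ satisfies $\varphi_y=q^*\varphi$. Also $\varphi_x=0$ on the axis, and $|\varphi|\le r^{1/4}+r$. Each coefficient of $\varphi$ in the eigenbasis of \eqref{eq:SL} is a combination of $r^{\pm\gamma}$ obeying the same bound, so it vanishes. Hence $zJ$ is a real constant. It is imaginary on the axis, so $J=0$, a contradiction.
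\end{proof}

\begin{lemma}\label{lem:tangent}
For large $t$ we have
\begin{gather*}
|\lambda'|\le C\eps^{3/4},\qquad|J_t|\le C(\eps/\rho)^{3/4},\qquad|\varphi_t|\le C\eps^{3/4}\rho^{1/4}e^{-\beta_0x},\\
|\p_tq|\le C\eps^{3/4}\rho^{-7/4},\qquad|\p_tg|\le C\eps^{3/4}\rho^{-17/12}.
\end{gather*}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:corner}, there is $R$ such that Lemma \ref{lem:gap} applies with $r_1=R\eps$ and $r_2=1/R$. Let $N_1$ and $N_2$ be the suprema of $|J_t|$ over the parts of $D$ where $|z|\le2R\eps$ and $|z|\ge1/(2R)$, respectively. Then
\begin{equation}\label{eq:N12}
|J_t|\le C\big(N_1(\eps/\rho)^{3/4}+N_2\big)\quad\text{in }D,\qquad|\lambda'|\le CN_2 .
\end{equation}
We have
\begin{equation}\label{eq:Phi}
\Phi_t(z)=-e^{f(z)}\int_{-i}^ze^{-f}\,\p_tf\,dz ,
\end{equation}
so $\Phi_t=O(N_2)$ for $1\le x\le x_0$. Lemma \ref{lem:tail}, equation \eqref{eq:Tphi} and Schauder estimates give
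\begin{equation}\label{eq:tailJ}
|\varphi_t|+|J_t-J_t(\infty)|\le CN_2e^{-\beta_0x}\qquad(x\ge1).
\end{equation}

We claim that $N_2\le C\eps^{3/4}N_1$. Otherwise, along a sequence $t\to\infty$, the flows $f_t$ converge on $D\setminus\{0\}$, and $J_t/N_2$ converges to a Jacobi field of the limit. This field is bounded by \eqref{eq:N12}. By \eqref{eq:tailJ} the convergence is uniform on $|z|\ge1/(2R)$, so the field is non-zero and tends to a constant at infinity. This contradicts Lemma \ref{lem:uniq}(2).

Next, $N_1\le C$. Otherwise a subsequence of $J_t(\eps z)/N_1$ converges to a non-zero Jacobi field of a limit of $f_t^\eps$. It is $O(|z|^{-3/4})$ and vanishes at $0$, since $J_t(0)=-\frac13$. This contradicts Lemma \ref{lem:uniq}(3).

The bounds for $\lambda'$ and $J_t$ follow. The integrand in \eqref{eq:Phi} is $O(\eps^{3/4}\rho^{-13/12})$. Integrating first along the axis and then along a path of length $O(\rho)$ gives $\Phi_t=O(\eps^{3/4}\rho^{1/4})$ for $x\le1$. For $x\ge1$ we use \eqref{eq:tailJ}. Finally $|J_t'|\le C\rho^{-1}(\eps/\rho)^{3/4}$ by Schauder estimates, and the last two bounds follow by differentiating \eqref{eq:q} and \eqref{eq:Tphi}.
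\end{proof}

Write $\hat f_t=f_t^{\eps}$ for the wave seen at the scale of its crest.

\begin{lemma}\label{lem:inner}
Every sequence $t_n\to\infty$ has a subsequence for which there are a flow $\hat f$ on $Q$, with potential $\hat q$, and a harmonic function $\hat\varphi\ne0$ with the following properties. With $t=t_n+s$ and $\eps=e^{-t}$,
\[
\hat f_t\to\hat f,\qquad\eps\,q_t(\eps x)\to\hat q(x),\qquad\eps^{-1}\varphi_t(\eps z)\to\hat\varphi(z),
\]
locally uniformly in $z$ and $s$. The limits do not depend on $s$. Moreover, $\hat\varphi$ is even, $\hat\varphi_y=\hat q\hat\varphi$ on the top, and at infinity $\hat\varphi=O(|z|^{1/4})$ and $x\hat q-1/\sqrt3=O(x^{-3/4})$. The last bound persists under $x\p_x$.
\end{lemma}

\begin{proof}
Along a subsequence, $\hat f_{t_n}\to\hat f$ and $J_{t_n}(e^{-t_n}z)\to\hat J$. Here $\hat J$ is a Jacobi field of $\hat f$ with $\hat J=O(|z|^{-3/4})$ and $\hat J(0)=-\frac13$. The Jacobi field $z\hat f'-\frac13$ has the same value at $0$. By Lemma \ref{lem:corner}, $\hat f^r\to f^*$ as $r\to\infty$, so this field tends to zero at infinity. By Lemma \ref{lem:gap} with $r_2\to\infty$, it is $O(|z|^{-3/4})$. Lemma \ref{lem:uniq}(3) now gives
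\[
\hat J=z\hat f'-\tfrac13 .
\]
Integrating along rays, $\hat f-f^*=O(|z|^{-3/4})$. With Schauder estimates this gives the statement on $\hat q$.

We have $\p_t\hat f_t=J_t(\eps z)-(z\hat f_t'-\frac13)$. Since the sequence was arbitrary, the above shows that $\p_t\hat f_t\to0$ locally uniformly as $t\to\infty$. So $\hat f_{t_n+s}\to\hat f$, and the rescaled fields $J_{t_n+s}$ converge to $\hat J$, locally uniformly in $s$. By \eqref{eq:Phi} and dominated convergence,
\[
\eps^{-1}\Phi_t(\eps z)\to\hat\Phi(z)=-e^{\hat f(z)}\int_{-i\infty}^ze^{-\hat f}\hat J\,dz=O(|z|^{1/4}).
\]
The function $\hat\varphi=\im\hat\Phi$ is non-zero because $\hat J\ne0$. The right side of \eqref{eq:Tphi} is $O(\eps^{3/4-2/3})$, so $\hat\varphi_y=\hat q\hat\varphi$.
\end{proof}

We next use the Fredholm theory for conical ends, see \cite{Kon} and \cite[Chapter 6]{KMR}, in the following form. Let $V_\gamma$ be the space of functions $u$ on the lower half-plane that are even in $x$ and satisfy $(1+r)^{j-1-\gamma}\nabla^ju\in L^2$ for $j\le2$. Let $\hat q$ be even and smooth, with $|x|\hat q\to1/\sqrt3$ in the sense of Lemma \ref{lem:inner}. If $\gamma$ is not the real part of an indicial root, then $(\Delta,\p_y-\hat q)$ is Fredholm from $V_\gamma$ to the corresponding weighted space of data. Its range consists of the data orthogonal to its kernel in $V_{-\gamma}$.

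\begin{lemma}\label{lem:osc}
There is a complex number $\zeta\ne0$ such that
\[
\hat\varphi=\re(\zeta r^{i\mu})\cosh\mu\omega+O(r^{-1/4})\qquad\text{as }r\to\infty,
\]
and the expansion may be differentiated once with $r\p_r$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of even harmonic functions $\varphi=O(r^{1/4})$ with $\varphi_y=\hat q\varphi$. We first show that $\mathcal V=\R\hat\varphi$. For $\varphi\in\mathcal V$, the function $K$ in \eqref{eq:plot} is a Jacobi field of order $O(r^{-3/4})$. If $K(0)=0$, then $K=0$ by Lemma \ref{lem:uniq}(3). Then $W\Phi$ is an imaginary constant, which vanishes by \eqref{eq:plot}. So the linear functional $\varphi\mapsto K(0)$ is injective on $\mathcal V$, which proves the claim.

Write $1+iz=\tilde re^{i\tilde\omega}$, and put $u_\zeta=\re(\zeta\tilde r^{i\mu})\cosh\mu\tilde\omega$. This function is even, harmonic and smooth up to the top. By \eqref{eq:mu} and Lemma \ref{lem:inner},
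\[
h_\zeta:=(\p_y-\hat q)u_\zeta=O(|x|^{-7/4}),
\]
and the bound persists under $x\p_x$. The kernel in $V_{1/4}$ lies in $\mathcal V$ by local estimates. So the problem $\Delta u=0$, $(\p_y-\hat q)u=h_\zeta$ has a solution in $V_{-1/4}$ as soon as $\int h_\zeta\hat\varphi=0$.

This is one real linear condition on $\zeta\in\mathbb C$, so it holds for some $\zeta\ne0$. Local estimates give $|u|+r|\nabla u|=O(r^{-1/4})$. Then $u_\zeta-u$ is a non-zero element of $\mathcal V$, and $\hat\varphi$ is a non-zero multiple of it.
\end{proof}

\begin{proposition}\label{prop:sin}
Let $t_n\to\infty$ be zeros of $\lambda'$. Then there are numbers $c_n\ne0$, for large $n$, such that
\[
\lambda'(t_n+s)/c_n\to e^{-s}\sin\mu s
\]
locally uniformly in $s\in\R$.
\end{proposition}

\begin{proof}
We may take $c_n=e^{\pi/2\mu}\lambda'(t_n+\pi/2\mu)$, so it is enough to prove the claim along a subsequence and with some normalization. Take the subsequence from Lemma \ref{lem:inner}, and put $\eps_n=e^{-t_n}$ and $t=t_n+s$.

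By \eqref{eq:Tphi}, $T_{t_n}\varphi_{t_n}=0$ and $T_t\varphi_t=\lambda'(t)g_t$. Since $\cC$ is symmetric,
\begin{equation}\label{eq:green}
\lambda'(t)\int g_t\varphi_{t_n}\,dx=\int(q_{t_n}-q_t)\,\varphi_t\varphi_{t_n}\,dx .
\end{equation}
By Lemma \ref{lem:tangent},
\[
\Big|\lambda'(t)\int(g_t-g_{t_n})\varphi_{t_n}\Big|\le C\eps_n^{9/4}\int\rho^{-7/6}e^{-\beta_0|x|}dx=O(\eps_n^{25/12})=o(\eps_n^2).
\]
So up to this error, the left side of \eqref{eq:green} is $\lambda'(t)I_n$, where $I_n=\int g_{t_n}\varphi_{t_n}$ does not depend on $s$.

The integrand on the right is bounded by $C\eps_n^{9/4}\rho^{-5/4}e^{-\beta_0|x|}$. The region $|x|\ge1$ contributes $o(\eps_n^2)$. In the rest we rescale by $\eps_n$ and use dominated convergence. With $\hat\varphi_s(z)=\hat\varphi(e^sz)$ and $\hat q_s(x)=e^s\hat q(e^sx)$, we obtain
\[
\eps_n^{-2}I_n\,\lambda'(t_n+s)\to e^{-s}\int_\R(\hat q-\hat q_s)\,\hat\varphi_s\hat\varphi\,dx ,
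\]
locally uniformly in $s$. We have $\p_y\hat\varphi_s=\hat q_s\hat\varphi_s$. Green's formula on large half discs and Lemma \ref{lem:osc} give
\begin{align*}
\int_\R(\hat q-\hat q_s)\hat\varphi_s\hat\varphi\,dx
&=-\lim_{r\to\infty}\int_{-\pi/2}^{\pi/2}\big(\hat\varphi_s\,r\p_r\hat\varphi-\hat\varphi\,r\p_r\hat\varphi_s\big)\,d\omega\\
&=-\mu|\zeta|^2\sin\mu s\int_{-\pi/2}^{\pi/2}\cosh^2\mu\omega\,d\omega .
\end{align*}
Since $\zeta\ne0$, the proposition follows.
\end{proof}

\subsection{Gluing}
Fix $\lambda\in(0,1)$ and waves $(\lambda,w_1),\dots,(\lambda,w_M)\in\cS$ with $\ker L_{w_i}=\R w_i'$. Let $\kappa\in(0,\pi/2)$ satisfy $\kappa\cot\kappa=\lambda$. For a function $u$ on $\R$ and a $1$-Lipschitz function $d$, put
\[
|u|_k(x)=\|u\|_{H^k(x-1,x+1)},\qquad\|u\|_k=\sup|u|_k,\qquad\|u\|_{k,\beta d}=\sup e^{\beta d}|u|_k .
\]

Away from the origin, the kernel of $\cC$ and the Poisson kernel of the strip decay like $e^{-\pi|x|}$. The poles of the symbol of $\cG=(\cC-\lambda)^{-1}$ are imaginary. They are $\pm i\kappa$ and points of modulus greater than $\pi$. So the kernel of $\cG$ is $\gamma_0e^{-\kappa|x|}$ with $\gamma_0>0$, plus a remainder which decays like $e^{-\pi|x|}$ together with its derivatives. Treating nearby intervals by Plancherel's theorem and distant ones by these bounds, we obtain
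\begin{equation}\label{eq:ker}
\begin{aligned}
\|\cC u\|_{k,\beta d}&\le C\|u\|_{k+1,\beta d}&&(0\le\beta<\pi),\\
\|\cG h\|_{k+1,\beta d}&\le C\|h\|_{k,\beta d}&&(0\le\beta<\kappa),\\
\|\cG h-\gamma_0e^{-\kappa|\cdot|}*h\|_{k+1,\beta d}&\le C\|h\|_{k,\beta d}&&(0\le\beta<\pi).
\end{aligned}
\end{equation}
For $\beta<\pi$, the $L^2$-norm of $\nabla U_u$ over $(x-1,x+1)\times(-1,0)$ is likewise at most $Ce^{-\beta d(x)}\|u\|_{1,\beta d}$.

Fix an odd function $\ee\in C_c^\infty(\R)$, $\ee\ne0$, with $\ee\ge0$ on $(0,\infty)$. Then $\langle w_i,\ee\rangle=0$ and $\langle w_i',\ee\rangle<0$. A \emph{configuration} consists of letters $i_j\in\{1,\dots,M\}$ and points $p_j$, $j\in\Z$, with $p_0=0$, such that the sequences $i_j$ and $\ell_j=p_{j+1}-p_j>0$ have a common period $n$. We put
\[
\ell=\min\ell_j,\qquad \ee_j=\ee(\cdot-p_j),\qquad w^0=\sum_jw_{i_j}(\cdot-p_j).
\]
Below, all constants and all limits as $\ell\to\infty$ are uniform in the configuration, including $n$.

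\begin{proposition}\label{prop:glue}
For every configuration with large $\ell$ there are an admissible $p_n$-periodic function $w$ and numbers $\nu_j$ such that
\begin{equation}\label{eq:forced}
E_\lambda(w)=\sum_j\nu_j\ee_j,\qquad\langle w,\ee_j\rangle=0,
\end{equation}
and $\|w-w^0\|_2+\max|\nu_j|\to0$ as $\ell\to\infty$. Let $S_j$ be the value of \eqref{eq:S} at $x_j=\frac12(p_j+p_{j+1})$. Then $S_j$ depends continuously on $\ell_1,\dots,\ell_n$, and
\begin{equation}\label{eq:Sj}
c_0e^{-\kappa\ell_j}\le S_j\le C_0e^{-\kappa\ell_j}
\end{equation}
with constants $c_0,C_0>0$. Moreover, $|w|_1\le Ce^{-\kappa d/2}$, where $d$ is the distance to $\{p_j\}$.
\end{proposition}

\begin{proof}
\emph{Step 1. Existence.} As $\ell\to\infty$, we have $\|E_\lambda(w^0)\|_1\to0$ and $\langle w^0,\ee_j\rangle\to0$. On periodic functions, the linearization of \eqref{eq:forced},
\[
(v,\nu)\mapsto\Big(L_{w^0}v-\sum\nu_j\ee_j,\ (\langle v,\ee_j\rangle)_j\Big),
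\]
is Fredholm of index zero. We claim that its inverse is uniformly bounded, for the norms $\|\cdot\|_2$, $\|\cdot\|_1$ and the maximum norm on sequences.

We first note that a solution of $L_{w_i}v=\nu\ee$, $\langle v,\ee\rangle=0$ with $\|v\|_2<\infty$ is trivial. Indeed, $(\cC-\lambda)v$ decays exponentially, so $v\in H^2(\R)$ by \eqref{eq:ker}. Pairing with $w_i'$ gives $\nu=0$. Then $v\in\R w_i'$, and so $v=0$.

If the claim fails, there are configurations with $\ell\to\infty$ and pairs $(v,\nu)$ of norm one whose images tend to zero. Translating to a point $p_j$ where $|\nu_j|$ is largest and passing to the limit shows that $\max|\nu_j|\to0$. By \eqref{eq:L}, \eqref{eq:ker} and interpolation,
\[
\|v\|_2\le C\big(\|L_{w^0}v\|_1+\|v\|_{L^\infty}\big).
\]
So $|v|\ge c$ at some point. Translating to that point, we obtain in the limit a non-zero bounded solution either of the problem for one wave or of $(\cC-\lambda)v=0$. Neither exists, and the claim is proved.

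The map $E_\lambda$ is quadratic, with bounds independent of the configuration. The contraction principle therefore gives a solution with the stated limit, unique in a ball of fixed radius. It is admissible for large $\ell$. By uniqueness and compactness it depends continuously on the $\ell_j$ in $H^1_{\rm loc}$. The same holds for $S_j$, since $S$ is constant near $x_j$ by \eqref{eq:Sprime} and may be averaged there.

\emph{Step 2. Decay.} Fix $\beta\in(\kappa/2,\kappa)$, and put
\[
h=(\cC-\lambda)w=\lambda\cN(w)+\sum\nu_j\ee_j .
\]
Given $a>0$, there is $R$ such that $|w|_1\le a$ on $\{d\ge R\}$ for large $\ell$. By \eqref{eq:ker},
\[
\|w\|_{1,\beta d}\le C\|h\|_{0,\beta d}\le Ca\|w\|_{1,\beta d}+C_R .
\]
The left side is finite, so it is uniformly bounded if $a$ is small. Since $2\beta<\pi$, it follows that
\begin{equation}\label{eq:decay}
\|w^2\|_{1,2\beta d}+\|h\|_{0,2\beta d}\le C .
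\end{equation}

\emph{Step 3. The troughs.} Define
\[
a_j^+=\gamma_0\int_{-\infty}^{x_j}e^{\kappa(x-p_j)}h\,dx,\qquad a_j^-=\gamma_0\int_{x_j}^\infty e^{-\kappa(x-p_{j+1})}h\,dx,
\]
and $w^\flat=a_j^+e^{-\kappa(x-p_j)}+a_j^-e^{\kappa(x-p_{j+1})}$. Then
\[
\gamma_0e^{-\kappa|\cdot|}*h-w^\flat=-2\gamma_0\int_{x_j}^x\sinh\big(\kappa(x-x')\big)\,h(x')\,dx' .
\]
We have $d(x)\ge\ell_j/2-|x-x_j|$ and $\kappa<2\beta<\pi$. So \eqref{eq:ker} and \eqref{eq:decay} give
\[
|w-w^\flat|_1+|w^2|_1\le Ce^{-\beta\ell_j}e^{2\beta|x-x_j|}\qquad\text{on }\R .
\]
The harmonic extension of $w^\flat$ is $w^\flat\sin\kappa(y+1)/\sin\kappa$. For it, the quadratic part of \eqref{eq:S} equals
\[
\frac\varsigma2\big(\kappa^2(w^\flat)^2-(\p_xw^\flat)^2\big)=2\varsigma\kappa^2a_j^+a_j^-e^{-\kappa\ell_j},\qquad\varsigma=\int_0^1\frac{\sin^2\kappa s}{\sin^2\kappa}\,ds>0 .
\]
We average \eqref{eq:S} over $|x-x_j|\le1$. All other terms are $O(e^{-(\kappa/2+\beta)\ell_j})$, so
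\[
S_j=\big(2\varsigma\kappa^2a_j^+a_j^-+o(1)\big)e^{-\kappa\ell_j}.
\]

By \eqref{eq:decay} and dominated convergence, $a_j^+=a(i_j)+o(1)$ and $a_j^-=a(i_{j+1})+o(1)$, where
\[
a(i)=\gamma_0\lambda\int e^{\kappa x}\cN(w_i)\,dx .
\]
It remains to see that $a(i)>0$. Since $\cC e^{\kappa x}=\lambda e^{\kappa x}$, we have $\int e^{\kappa x}\cC(w_i^2)=\lambda\int e^{\kappa x}w_i^2>0$. With $U=U_{w_i}$,
\[
\int e^{\kappa x}w_i\,\cC w_i=\iint e^{\kappa x}\big(|\nabla U|^2+\kappa UU_x\big)\ge\iint e^{\kappa x}\Big(U_y^2-\frac{\kappa^2}4U^2\Big)\ge0,
\]
because $U$ vanishes on the bottom and $\kappa<2$. This proves \eqref{eq:Sj}.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B} and of Corollary \ref{cor:C}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We take the curve from Proposition \ref{prop:curve}. By Lemma \ref{lem:tangent}, $\lambda'$ is integrable, so $\lambda(t)$ converges. The limit lies in $(0,1)$ by Proposition \ref{prop:bounds}. This proves (1).

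By Proposition \ref{prop:index}, $\lambda'$ has arbitrarily large zeros. The function $e^{-s}\sin\mu s$ changes sign at $s=\pi/\mu$. So by Proposition \ref{prop:sin}, every sufficiently large zero $t$ is followed by a zero at $t+\pi/\mu+o(1)$. Iterating, we obtain zeros $t_k$ with $t_{k+1}-t_k\to\pi/\mu$.

Let $c_k$ be given by Proposition \ref{prop:sin} for this sequence, and put $d_k=\lambda(t_{k+1})-\lambda(t_k)$. Integrating over the first and the second half period, we find
\[
\frac{d_k}{c_k}\to\frac{\mu(1+e^{-\pi/\mu})}{1+\mu^2},\qquad\frac{d_{k+1}}{d_k}\to-e^{-\pi/\mu}.
\]
Therefore
\[
\lambda_\infty-\lambda(t_k)=\sum_{j\ge k}d_j=\frac{d_k\,(1+o(1))}{1+e^{-\pi/\mu}},
\]
which proves (2). It also follows that
\[
\frac{\lambda(t_k+s)-\lambda_\infty}{c_k}\to-\frac{e^{-s}(\sin\mu s+\mu\cos\mu s)}{1+\mu^2}
\]
in $C^1_{\rm loc}$. The limit has a simple zero in $(0,\pi/\mu)$, which proves (3). The waves at the parameters $t_k^*$ have the same $\lambda$ and different crest parameters, so their heights differ.
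\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}(3) and Proposition \ref{prop:curve}, the chosen waves satisfy $\ker L_{w_i}=\R w_i'$. So Proposition \ref{prop:glue} applies with $\lambda=\lambda_\infty$.

First let $(i_j)$ have period $n$. Put
\[
\ell_-=\kappa^{-1}\log(c_0/\delta),\qquad\ell_+=\kappa^{-1}\log(C_0/\delta),
\]
and let $(\ell_1,\dots,\ell_n)$ range over the cube $[\ell_-,\ell_+]^n$. If $\delta$ is small, independently of $n$, then Proposition \ref{prop:glue} applies on the whole cube. By \eqref{eq:Sj}, $S_j\ge\delta$ on the face $\ell_j=\ell_-$, and $S_j\le\delta$ on the face $\ell_j=\ell_+$. The Poincar\'e--Miranda theorem gives a point of the cube where $S_j=\delta$ for all $j$. At this point, \eqref{eq:Sprime} yields
\[
0=S_j-S_{j-1}=\nu_j\langle w',\ee_j\rangle .
\]
The last factor is close to $\langle w_{i_j}',\ee\rangle\neq0$. So all $\nu_j$ vanish, and $w$ solves Babenko's equation with $S=\delta$. By Lemma \ref{lem:bab}, it defines a periodic steady wave with the stated mass flux and flow force. The bounds on its derivatives depend only on $\|w\|_2$ and on the lower bounds in the admissibility condition, so they are uniform.

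Put $X_j=\int_0^{p_j}(1+\cC w)\,dx$. The decay estimate in Proposition \ref{prop:glue} gives $X_{j+1}-X_j=\ell_j+O(1)$. Since $\|w-w^0\|_2\to0$, the profile $\eta(X_j+\cdot)$ approaches $\eta_{i_j}$ uniformly on bounded intervals as $\delta\to0$. Far from the points $X_j$, both profiles are uniformly small. This proves the stated approximation.

An arbitrary sequence is a pointwise limit of periodic ones. For fixed $\delta$, all the above bounds are independent of the sequence. So a subsequence of the corresponding solutions $w$ and points $p_j$ converges locally. The limit is an admissible solution with $S=\delta$ and satisfies the same estimates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Take the closure of the set of translates of the waves in Theorem \ref{thm:B}. It is compact by the uniform bounds, and it consists of steady waves with the same three invariants.

The heights of $\eta_1,\dots,\eta_M$ are positive and pairwise different. Hence there is $c>0$ with the following property for small $\delta$. If two of the profiles, possibly translated, differ by less than $c$ on an interval, then their humps inside this interval correspond to each other in order and carry the same letters.

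The $M^n$ words of length $n$ therefore give profiles that are pairwise $c$-separated on an interval of length at most $(n+2)(\kappa^{-1}\log(1/\delta)+C)$. This gives the bound on the entropy. For the same reason, waves that are translates of each other have sequences that differ by a shift, and a periodic wave has a periodic sequence. There are uncountably many shift classes of non-periodic sequences, and the corollary follows.
\end{proof}

\end{document}
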